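# Failure of the Eyring–Kramers law and Kramers turnover for the two-dimensional nonlinear wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study transitions between the two wells of the renormalized cubic wave equation on a two-dimensional torus of side less than $2\pi$, in equilibrium at low temperature $\varepsilon$. For the Hamiltonian equation, we prove that the first transition takes longer than the Eyring–Kramers time by a factor of at least $\varepsilon^{-1/2+}$. This disproves the expected approximation by a two-state Markov chain with the Eyring–Kramers rate. As an application of the same argument, we compute the transmission coefficient of the stochastic equation for friction near $\varepsilon$ and obtain the turnover formula of Mel'nikov and Meshkov.

## 1. Introduction

### 1.1. Metastability for nonlinear wave equations

We consider the nonlinear wave equation
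$$\partial_t^2u+\gamma\partial_tu-\Delta u-u+u^3=\sqrt{2\gamma\varepsilon}\,\xi,\qquad x\in\mathbb T^2=(\mathbb R/L\mathbb Z)^2,\quad 0<L<2\pi. \tag{1.1}$$
Here $\gamma\ge0$ is the friction, $\varepsilon>0$ is the temperature, and $\xi$ is a space-time white noise. The measure on $\mathbb T^2$ is normalized to have mass one. For $\gamma=0$, the equation is Hamiltonian and only the initial data are random. At low temperature, the Gibbs measure concentrates near the wells $u=\pm1$, which are separated by the saddle $u=0$. We ask how long a solution stays in one well.

For the parabolic counterpart of (1.1), the answer is the Eyring–Kramers law. See Berglund–Gentz [4] in one dimension, and Berglund–Di Gesù–Weber [3] and Tsatsoulis–Weber [24] in two. For finite-dimensional systems with inertia and fixed positive friction, see Lee–Ramil–Seo [14].

For wave equations, Newhall and Vanden-Eijnden [18] computed in one dimension the frequency $\nu$ with which the spatial mean of a stationary solution crosses zero. Barashkov and Laarne [2] treated dimensions two and three. They proved that $\nu$ is given by the Eyring–Kramers expression, namely $e^{-1/(4\varepsilon)}$ times a renormalized determinant. For $\gamma=0$ in two dimensions, they also showed that asymptotically every crossing leads from one well to the other.

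A frequency does not determine a waiting time, and two questions remained.

1. Is $1/\nu$ the time needed to leave a well? In [2, Section 2.1] this is expected to hold as $\varepsilon\to0$, with the dynamics approaching a two-state Markov process. The one-dimensional simulations in [18], however, show correlated crossings on short intervals. See also [21] for related numerical evidence.
2. How does the rate depend on the friction? The transmission coefficient for $\gamma>0$, and the resulting interpolation between the Hamiltonian and parabolic theories, are raised as open problems in [2].

For a single particle, the dependence on weak friction is the turnover problem of Kramers [13], for which Mel'nikov and Meshkov [17] derived a formula. It is not clear that their formula should apply to a field, since the infinitely many other modes form a second heat bath.

We answer the first question in the negative and the second in the turnover regime.

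### 1.2. The renormalized equation

Let $\{e_n\}$ be a real orthonormal Fourier basis of the mean-zero functions, with $-\Delta e_n=\lambda_ne_n$. Since $L<2\pi$, we have $\omega_n^2:=\lambda_n-1\gtrsim\lambda_n$. Let $P_N$ project onto the constants and the modes with $\lambda_n\le N^2$. All sums over modes are restricted to this range. Set $\sigma_N=\sum_n\omega_n^{-2}$, and let $H_j(\cdot\,;\sigma)$ be the Hermite polynomial with variance $\sigma$.

As in [2], we work with the truncated Wick ordered equation
$$\partial_t^2u+\gamma\partial_tu-\Delta u-u+P_NH_3(u;\varepsilon\sigma_N)=\sqrt{2\gamma\varepsilon}\,P_N\xi,\qquad u=P_Nu, \tag{1.2}$$
and prove estimates that are uniform in $N$. This finite-dimensional system preserves the Gibbs measure with density proportional to
$$\exp\Big(-\frac1\varepsilon\int\tfrac12(\partial_tu)^2+\tfrac12|\nabla u|^2-\tfrac12u^2+\tfrac14H_4(u;\varepsilon\sigma_N)\,dx\Big).$$
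Let $\mathbb P$ be the law of the stationary solution. We put
$$m(t)=\int u(t,x)\,dx,\qquad \tau=\inf\{t>0:m(0)m(t)<0\},$$
and we let $\nu$ be the expected number of zeros of $m$ per unit time.

Write $u=m+\sqrt\varepsilon\,\varphi$, $p=\dot m$, and ${:}\varphi^j{:}=H_j(\varphi;\sigma_N)$. By the binomial formula for Hermite polynomials, (1.2) becomes
$$dp=(m-m^3)\,dt+dR,\qquad dR=-(\gamma p+\zeta)\,dt+\sqrt{2\gamma\varepsilon}\,dB, \tag{1.3}$$
$$\partial_t^2\varphi+\gamma\partial_t\varphi+(-\Delta-1+3m^2)\varphi+\Pi F=\sqrt{2\gamma}\,\Pi\xi. \tag{1.4}$$
Here $\Pi$ projects onto the retained nonconstant modes, $B$ is a Brownian motion independent of $\Pi\xi$, and
$$F=3\sqrt\varepsilon\,m\,{:}\varphi^2{:}+\varepsilon\,{:}\varphi^3{:},\qquad \zeta=\sqrt\varepsilon\int F\,dx.$$

### 1.3. Main results

**Theorem 1.1.** *Let $0<L<2\pi$ and $\kappa>0$. There are $C,\varepsilon_0>0$ such that, for all $N$, $\varepsilon\le\varepsilon_0$, $0\le\gamma\le\varepsilon$, and $T>0$,*
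$$\mathbb P(\tau<T)\le\nu\Big(C\log\tfrac1\varepsilon+\varepsilon^{-\kappa}\big(\sqrt\varepsilon+\sqrt{\gamma/\varepsilon}\,\big)T\Big). \tag{1.5}$$
*In particular, for $\gamma=0$ and every $\kappa>0$,*
$$\varepsilon^{\frac12-\kappa}\,\nu\,\tau\longrightarrow\infty\quad\text{in probability as }\varepsilon\to0,$$
*uniformly in $N$.*

Thus, on the Eyring–Kramers time scale $1/\nu$, the sign of $m$ converges to a process that never jumps, and $\nu\,\mathbb E\tau\to\infty$. The frequency computed in [2] is carried by rare bursts. The proof shows that, for $\gamma=0$, all but a fraction $\varepsilon^{1/2-\kappa}$ of the crossings are followed by another within time $C\log\frac1\varepsilon$.

For the second result, define
$$\Upsilon(\alpha)=\exp\Big(-2\sum_{j\ge1,\ j\text{ odd}}\frac1j\operatorname{erfc}\sqrt{j\alpha/3}\Big),\qquad\alpha>0.$$

**Theorem 1.2.** *Let $0<L<2\pi$. There is $\theta>0$ such that, for small $\varepsilon$,*
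$$\mathbb P\big(m(0)m(t)<0\big)=\Big(\Upsilon(\gamma/\varepsilon)+O(\varepsilon^{1/6})\Big)\nu t, \tag{1.6}$$
*uniformly in $N$, in $\varepsilon^{1+\theta}\le\gamma\le\varepsilon^{1-\theta}$, and in $\varepsilon^{-1/2}\le t\le\varepsilon^{-1-2\theta}$. The upper bound in (1.6) holds for all $t\ge\varepsilon^{-1/2}$.*

This identifies $\Upsilon(\gamma/\varepsilon)$ as the transmission coefficient in the reactive flux sense of Chandler [6]. The range of times extends beyond the damping time $1/\gamma$ by a power of $\varepsilon^{-1}$.

In terms of $A(d)=\exp(-\sum_{j\ge1}j^{-1}\operatorname{erfc}(\sqrt{jd}/2))$, we have $\Upsilon(\alpha)=A(d)^2/A(2d)$ with $d=4\alpha/3$. This is the double-well formula of [17]. It satisfies $\Upsilon(\alpha)\sim2\alpha/3$ as $\alpha\to0$ and $\Upsilon(\alpha)\to1$ as $\alpha\to\infty$. Hence (1.6) covers the crossover from energy diffusion to transition state theory.

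Our starting point is the method of Gubinelli, Koch, and Oh [11], which builds on [5, 8]. We subtract from $\varphi$ a Gaussian solution of the linear equation, Wick order its powers, and control the remainder through the derivative gained by the wave propagator. Here this must be done around the large random background $m(t)$, and for times on which Gronwall's inequality would lose powers of $\varepsilon$.

The additional ingredient is algebraic. After a crossing, $m$ follows the homoclinic orbit $\sqrt2\operatorname{sech}t$, so the other modes feel the potential $6\operatorname{sech}^2t$. This potential is reflectionless. We express this fact through a quadratic invariant, which controls the remainder and also yields a modified energy for $m$. The modified energy needs a divergent, time-dependent counterterm. It shows that one excursion transfers only $O(\varepsilon^{3/2-})$ energy to the other modes, whereas a typical crossing clears the barrier by order $\varepsilon$.

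Quadratic invariants of time-dependent oscillators are classical [15], as is the Lamé structure of the linearized cubic equation; see for instance [10]. Renormalized modified energies were used for another purpose by Oh and Tzvetkov [20].

**Remark 1.3.** Both theorems pass to any limit in law as $N\to\infty$, and in particular to the renormalized flows of [19, 12] (see [23] for polynomial nonlinearities). Indeed, $\nu$ converges by (2.1) and (2.2) below, the event $\{\tau<T\}$ is open for uniform convergence of $m$, and the limiting law of $m(t)$ has no atom.

**Remark 1.4.** Adding a bounded constant to $\sigma_N$, to match the convention of [2], adds only lower order terms to the Wick powers and does not affect the proofs. The proofs also apply on the circle of length $L<2\pi$, the setting of [18].

**Remark 1.5.** For $\gamma=0$, we prove no upper bound on $\tau$ and do not claim that the exponent $1/2$ is optimal. In the regime of Theorem 1.2, we do not prove an exponential law on the time scale $1/\nu$. That would also require mixing inside a well.

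## 2. On the solution seen from a crossing

Write $\varphi=\sum x_ne_n$ and $y_n=\dot x_n$. Let $\mu$ be the Gaussian measure under which the $x_n$ are independent and centered, with variances $\omega_n^{-2}$.

Under the Gibbs measure, $p$ and the $y_n$ are independent centered Gaussians of variances $\varepsilon$ and $1$. They are independent of $(m,\varphi)$, whose law is proportional to
$$e^{(m^2/2-m^4/4)/\varepsilon}\exp\Big(-\int\tfrac32m^2{:}\varphi^2{:}+\sqrt\varepsilon\,m\,{:}\varphi^3{:}+\tfrac\varepsilon4{:}\varphi^4{:}\,dx\Big)\,dm\,d\mu(\varphi). \tag{2.1}$$
By Jensen's inequality, the $\mu$-integral of the second factor is at least one. At $m=0$, Nelson's estimate [22, Chapter V] bounds this factor in $L^2(\mu)$, uniformly in $N$ and $\varepsilon\le1$.

Let $g$ be the density of $m$. The zeros of the $C^1$ process $m$ are almost surely simple, and the Kac–Rice formula [1, 18] gives
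$$\nu=\sqrt{2\varepsilon/\pi}\;g(0)\lesssim e^{-1/(4\varepsilon)}. \tag{2.2}$$
The last bound follows by restricting the normalizing integral to $|m-1|\le\sqrt\varepsilon$.

Extend the stationary solution to all real times. Let $\mathbb Q$ be the Palm measure of the zeros of $m$, with the sign of $u$ chosen so that $p(0)>0$. Let $0<\tau_1<\tau_2<\cdots$ be the subsequent zeros. We use the following standard facts [1, 7] for functionals $\Phi$ that are even under $u\mapsto-u$. First,
$$\mathbb E\sum_{t\in I:\,m(t)=0}\Phi\big(t,u(t+\cdot)\big)=\nu\int_I\mathbb E_{\mathbb Q}\Phi(t,u)\,dt. \tag{2.3}$$
Second, the $\tau_j$ are finite, and expectations under $\mathbb Q$ do not change when the origin is moved to $\tau_j$. They also do not change under time reversal, since $u(-t)$ has the same law as $u(t)$ as a stationary process.

Finally, define the energy of the mean by
$$h=\tfrac12p^2-\tfrac12m^2+\tfrac14m^4.$$
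By the Kac–Rice formula and the Markov property, under $\mathbb Q$ the process solves (1.2) for $t\ge0$ with the following independent data:

- $m(0)=0$, $p(0)>0$, and $h(0)/\varepsilon$ is exponential with mean one;
- the $y_n(0)$ are standard Gaussians;
- $\varphi(0)$ has the law (2.1) conditioned on $m=0$, whose density is bounded in $L^2(\mu)$.

**Conventions.** Fix a small $\eta>0$, put $T_0=\varepsilon^{-\eta}$, and assume $0\le\gamma\le\varepsilon^{1-\eta}$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le\varepsilon^{-C\eta}Y$ for small $\varepsilon$, with $C$ independent of $\eta$. An event is *overwhelming* if its complement has $\mathbb Q$-probability $O(\varepsilon^A)$ for every $A$. All statements are uniform in $N$ and $\gamma$.

We will repeatedly use the exponential martingale inequality in this form. If a continuous martingale starts at zero and has quadratic variation at most $a^2$, then its supremum is overwhelmingly at most $\varepsilon^{-\eta}a$.

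Let $\Psi=\sum\Psi_ne_n$ solve
$$\partial_t^2\Psi+\gamma\partial_t\Psi+(-\Delta-1)\Psi=\sqrt{2\gamma}\,\Pi\xi,\qquad(\Psi,\partial_t\Psi)|_{t=0}=(\varphi,\partial_t\varphi)|_{t=0}.$$
Given a finite family $\mathcal F$ of bounded deterministic sequences $q=(q_n)$, set
$$\mathcal M=\sum_{j=1}^3\|{:}\Psi^j{:}\|_{W^{-\frac18,\infty}}+\|\partial_t\Psi\|_{H^{-\frac98}}+\sum_{q\in\mathcal F}\Big(\Big|\sum_nq_n(\Psi_n^2-\omega_n^{-2})\Big|+\Big|\sum_n\frac{q_n}{\lambda_n}(\dot\Psi_n^2-1)\Big|\Big).$$

**Lemma 2.1.** *The event $\sup_{[0,T_0]}\mathcal M\le\varepsilon^{-\eta}$ is overwhelming.*

*Proof.* By the Cauchy–Schwarz inequality, we may assume that $\varphi(0)$ has law $\mu$. The pairs $(\Psi_n,\dot\Psi_n)$ are then independent stationary Gaussian processes. For a time increment $\delta_a$ of size $0<a\le1$, the equation gives
$$\mathbb E|\delta_a\Psi_n|^2\lesssim\min(\lambda_n^{-1},a^2),\qquad\mathbb E|\delta_a\dot\Psi_n|^2\lesssim\min(1,\lambda_na).$$
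The first bound and $\mathbb E\Psi_n^2\lesssim\lambda_n^{-1}$ give the covariance estimates used in the proof of [11, Proposition 2.1]. That proof bounds all moments of ${:}\Psi^j{:}$ in $C([0,1];W^{-1/8,\infty})$.

The remaining objects are $\partial_t\Psi$, with values in $H^{-9/8}$, and two kinds of scalar second order chaoses. Their second moments are bounded. The second moments of their increments are at most $C\sum_n\lambda_n^{-9/8}(\lambda_na)^{1/16}\lesssim a^{1/16}$. Hypercontractivity and Kolmogorov's criterion therefore bound all moments of $\sup_{[0,1]}\mathcal M$. Stationarity, Markov's inequality, and a union bound over unit intervals finish the proof. ∎

We also record the product estimate
$$\|fv_1v_2\|_{H^{-1/8}}\lesssim\|f\|_{W^{-1/8,\infty}}\|v_1\|_{H^{7/8}}\|v_2\|_{H^{7/8}}. \tag{2.4}$$
To see it, test against $w\in H^{1/8}$. The fractional Leibniz rule and the embedding $H^{7/8}\subset W^{1/8,16/3}$ bound $v_1v_2w$ in $W^{1/8,8/7}$, which is dual to $W^{-1/8,8}$.

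## 3. Proof of Theorem 1.1

### 3.1. A quadratic invariant

Put $s=m^2$, and let primes denote derivatives in $s$. For each mode, define the polynomials
$$\Omega_n=\omega_n^2+3s,\qquad b_n=1-\frac{3s}{2\lambda_n}+\frac{9s^2}{4\lambda_n(\lambda_n+3)},$$
and define $c_n$ by $c_n(0)=\omega_n^2$ and $c_n'=-\Omega_nb_n'$. Set
$$I_n(x,y)=\tfrac12b_ny^2-mp\,b_n'\,xy+\tfrac12c_nx^2.$$

**Lemma 3.1.** (i) *Suppose that $dx=y\,dt$ and $dy=-\Omega_nx\,dt+dG$, where $G$ is a continuous semimartingale having zero covariation with $B$. Then*
$$dI_n=-h(2b_n'+4sb_n'')xy\,dt-mb_n'xy\,dR+(b_ny-mp\,b_n'x)\,dG+\tfrac12b_n\,d\langle G\rangle. \tag{3.1}$$

(ii) *If $|h|$ is sufficiently small, depending only on $L$, then $I_n(x,y)\asymp y^2+\lambda_nx^2$ uniformly in $n$.*

*Proof.* We drop the index and write $b=1+\beta_1s+\beta_2s^2$. Then $c=\omega^2(2-b)-\frac32\beta_1s^2-2\beta_2s^3$. We claim that
$$c=\Omega b+(2s-\tfrac32s^2)b'+(2s^2-s^3)b''. \tag{3.2}$$
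Comparing coefficients reduces this to $3+2\lambda\beta_1=0$ and $3\beta_1+2(\lambda+3)\beta_2=0$, and both hold.

By (1.3) and the definition of $h$,
$$ds=2mp\,dt,\qquad d(mp)=(2h+2s-\tfrac32s^2)\,dt+m\,dR,\qquad m^2p^2=s^2-\tfrac12s^3+2hs.$$
Apply Itô's formula to $I$, and consider the terms not involving $R$ or $G$. The coefficient of $y^2\,dt$ vanishes. The coefficient of $x^2\,dt$ is $mp(c'+\Omega b')=0$. The coefficient of $xy\,dt$ is
$$c-\Omega b-(2h+2s-\tfrac32s^2)b'-2m^2p^2b'',$$
which equals $-h(2b'+4sb'')$ by (3.2). Since $I$ is linear in $p$, the only Itô correction comes from $G$. This proves (i).

For (ii), note that $\min_sb=3(\lambda-1)/(4\lambda)$ is bounded below. By (3.2), the polynomial $bc-(s^2-\frac12s^3)(b')^2$ has zero derivative. Hence
$$bc-(mp\,b')^2=\omega^2-2hs(b')^2.$$
If $|h|$ is small, then $|m|,|p|\le2$ and the right-hand side is at least $\omega^2/2$. In the variables $(\sqrt\lambda\,x,y)$, the form $I$ thus has bounded coefficients, a positive diagonal entry, and determinant bounded below. ∎

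### 3.2. The renormalized energy of the mean

Set
$$\Theta(t)=\int_0^tp^2\,dt',\qquad M(t)=\int_0^tp\,dB.$$

**Proposition 3.2.** *On an overwhelming event, the following hold for all $t\in[0,T_0]$. We have $|m|,|p|\le2$ and*
$$h\prec\varepsilon,\qquad\zeta\prec\varepsilon|m|+\varepsilon^{3/2},\qquad M\prec1, \tag{3.3}$$
$$h(t)=h(0)-\gamma\Theta(t)+\sqrt{2\gamma\varepsilon}\,M(t)+O_\prec\big(\varepsilon m^2+\varepsilon|mp|+\varepsilon^{3/2}\big). \tag{3.4}$$

*Proof.* The polynomials $\lambda_n(1-b_n)$ and $\Omega_n-c_n$ vanish at $s=0$, and their coefficients are bounded in $n$. We take these coefficient sequences as the family $\mathcal F$.

Write $\varphi=\Psi+v$, and put $\|v\|^2=\sum_n\lambda_n^{-1/8}(\lambda_nv_n^2+\dot v_n^2)$. Let $T_*$ be the minimum of $T_0$ and the first time at which one of the bounds
$$\mathcal M\le\varepsilon^{-\eta},\qquad|h|\le\varepsilon^{1/2},\qquad\|v\|\le\varepsilon^{-3\eta} \tag{3.5}$$
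fails. We work on $[0,T_*]$, with all martingales stopped at $T_*$. We may assume that $h(0)\le\varepsilon^{1-\eta}$, since this event is overwhelming.

*Step 1: bounds on $\varphi$.* We have
$${:}\varphi^2{:}={:}\Psi^2{:}+2\Psi v+v^2,\qquad{:}\varphi^3{:}={:}\Psi^3{:}+3{:}\Psi^2{:}v+3\Psi v^2+v^3.$$
By (2.4) and $H^{7/8}\subset L^6$, both are $O_\prec(1)$ in $H^{-1/8}$. This gives the bound on $\zeta$ in (3.3), together with
$$\|F\|_{H^{-1/8}}\prec\varepsilon^{1/2},\qquad\|\varphi\|_{H^{-1/8}}+\|\partial_t\varphi\|_{H^{-9/8}}\prec1. \tag{3.6}$$
Expanding the squares and applying the Cauchy–Schwarz inequality to the terms containing $v$, we also get
$$\Big|\sum_nq_n(x_n^2-\omega_n^{-2})\Big|+\Big|\sum_n\frac{q_n}{\lambda_n}(y_n^2-1)\Big|\prec1,\qquad q\in\mathcal F. \tag{3.7}$$

*Step 2: the remainder.* The pair $(v_n,\dot v_n)$ starts at zero and satisfies the hypothesis of Lemma 3.1 with
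$$dG=-(\gamma\dot v_n+3m^2\Psi_n+F_n)\,dt.$$
Put $\mathcal E=\sum_n\lambda_n^{-1/8}I_n(v_n,\dot v_n)$, so that $\mathcal E\asymp\|v\|^2$.

In (3.1), the drift terms containing $h$, $\gamma$, or $\zeta$ contribute $O_\prec(\varepsilon^{1/2})$ to $\mathcal E$, by (3.5). The martingale term has quadratic variation $O_\prec(\gamma\varepsilon)$. Overwhelmingly, therefore,
$$\mathcal E(t)\le1+C\int_0^t\mathcal E^{1/2}\big(\|\Psi\|_{H^{-1/8}}+\|F\|_{H^{-1/8}}\big)dt'\le1+C\varepsilon^{-2\eta}\sup_{[0,t]}\mathcal E^{1/2}.$$
Thus $\|v\|\lesssim\varepsilon^{-2\eta}$, which improves the last bound in (3.5).

*Step 3: the modified energy.* By (1.3),
$$dh=\gamma(\varepsilon-p^2)\,dt+\sqrt{2\gamma\varepsilon}\,dM-3\varepsilon mp\Big(\sum_nx_n^2-\sigma_N\Big)dt-\varepsilon^{3/2}p\int{:}\varphi^3{:}\,dx\,dt. \tag{3.8}$$
The third term has the same size as $h$. To remove it, define
$$\mathcal D=\sum_n\Big(\tfrac12y_n^2+\tfrac12\Omega_nx_n^2-I_n(x_n,y_n)\Big)-\tfrac32\sigma_Nm(t)^2.$$
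The counterterm cancels the divergence of the sum. Indeed, using $c_n'=-\Omega_nb_n'$, we have
$$\mathcal D=\sum_n\Big[\tfrac12(1-b_n)(y_n^2-1)+mp\,b_n'x_ny_n+\tfrac12(\Omega_n-c_n)(x_n^2-\omega_n^{-2})+\frac3{2\omega_n^2}\int_0^sa\,b_n'(a)\,da\Big].$$
Since $|1-b_n|+|b_n'|+|b_n''|\lesssim\lambda_n^{-1}$, (3.6) and (3.7) give
$$\mathcal D\prec m^2+|mp|,\qquad\mathcal D(0)=0. \tag{3.9}$$

Apply (3.1) to $(x_n,y_n)$ with $dG=-(\gamma y_n+F_n)\,dt+\sqrt{2\gamma}\,dB_n$, where the $B_n$ are the Brownian components of $\Pi\xi$. With $z_n=(1-b_n)y_n+mp\,b_n'x_n$, we obtain
$$\begin{aligned}d\mathcal D={}&3mp\Big(\sum_nx_n^2-\sigma_N\Big)dt+h\sum_n(2b_n'+4sb_n'')x_ny_n\,dt+m\sum_nb_n'x_ny_n\,dR\\&-\sum_nz_nF_n\,dt-\gamma\sum_n\big[(1-b_n)(y_n^2-1)+mp\,b_n'x_ny_n\big]dt+\sqrt{2\gamma}\sum_nz_n\,dB_n.\end{aligned}$$
By (3.5)–(3.7), every drift term after the first is $O_\prec(\varepsilon^{1/2})$. The martingale terms have quadratic variation $O_\prec(\gamma)$.

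Multiply by $\varepsilon$ and add (3.8). The first term cancels the third term of (3.8). Overwhelmingly, we are left with
$$h(t)+\varepsilon\mathcal D(t)=h(0)-\gamma\Theta(t)+\sqrt{2\gamma\varepsilon}\,M(t)+O_\prec(\varepsilon^{3/2}).$$
With (3.9), this is (3.4).

Finally, $\langle M\rangle\le4T_0$, so $M\prec1$ overwhelmingly, and (3.4) gives $h\prec\varepsilon$. For small $\eta$ this improves the second bound in (3.5). By Lemma 2.1, $T_*=T_0$ on an overwhelming event. ∎

### 3.3. Passages and excursions

Put $r=\varepsilon^{1/4}$. We call a maximal time interval on which $|m|\le r$ a *passage*, and one on which $|m|>r$ an *excursion*. The first passage begins at time zero. We will use the identity
$$p^2=2h+m^2(1-\tfrac12m^2). \tag{3.10}$$
By (3.3), it shows that $p\ne0$ when $|m|=r$, so passages and excursions alternate.

During a passage, $|p|\lesssim r$, and the error in (3.4) is $O_\prec(\varepsilon^{3/2})$. We add to our overwhelming event the bounds
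$$B\prec1,\qquad\int_0^tp\,\mathbf 1_{|m|\le r}\,dB\prec r\qquad\text{on }[0,T_0].$$
Then (3.4) shows that $h$ varies by at most $\delta/2$ during any passage, where
$$\delta=\varepsilon^{-C_0\eta}\big(\varepsilon^{3/2}+r\sqrt{\gamma\varepsilon}\,\big)$$
and $C_0$ is a suitable absolute constant. Call a passage *regular* if $|h|\ge\delta$ when it begins.

**Lemma 3.3.** *On this event, and within $[0,T_0]$, the following hold.*

(i) *A regular passage lasts at most $C\log\frac1\varepsilon$ and increases $\Theta$ by $O(\varepsilon^{1/2})$. A complete regular passage contains exactly one zero of $m$ if it begins with $h>0$. It contains none if it begins with $h<0$.*

(ii) *An excursion lasts at most $C\log\frac1\varepsilon$. A complete excursion increases $\Theta$ by $\frac43+O_\prec(\varepsilon^{1/2})$.*

*Proof.* Let $\tilde p=p-\sqrt{2\gamma\varepsilon}\,B$. This function is $C^1$, and $\tilde p-p\prec\varepsilon$.

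(i) Throughout the passage, $h$ keeps its sign and $p^2+m^2\ge2|h|\ge\delta\ge\varepsilon^{3/2}$. If $h>0$, then (3.10) shows that $p\ne0$, so $m$ is monotone and vanishes once. If $h<0$, then $m$ cannot vanish.

For the duration, let $w=m\tilde p$. Then $|w|\le p^2+m^2\lesssim r^2$. By (3.3),
$$\dot w=p\tilde p+m(m-m^3-\gamma p-\zeta)\ge\tfrac12(p^2+m^2)\ge\tfrac14(|w|+\delta).$$
The last inequality bounds the duration by $C\log\frac1\varepsilon$. The first bounds the increment of $\Theta$ by $Cr^2$.

(ii) By symmetry, let $m>0$. For $r\le m\le\sqrt2-r^2$, (3.3) and (3.10) give
$$|p|=m\sqrt{1-m^2/2}\,\big(1+O_\prec(\varepsilon^{1/2})\big).$$
Thus $m$ traverses this range monotonically, in time $O(\log\frac1\varepsilon)$.

For $m\ge\sqrt2-r^2$, we have $|p|\lesssim r$ and $\frac d{dt}\tilde p\le-1$. So $m$ leaves this region within time $O(r)$, with $p<0$, and then returns monotonically to $r$. Since $p^2dt=|p|\,|dm|$, the increment of $\Theta$ is
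$$2\int_0^{\sqrt2}m\sqrt{1-m^2/2}\,dm+O_\prec(\varepsilon^{1/2})=\tfrac43+O_\prec(\varepsilon^{1/2}).\qquad∎$$

### 3.4. The first transition

*Proof of Theorem 1.1.* Let $\gamma\le\varepsilon$, put $D=\varepsilon^{3/2}+\sqrt{\gamma\varepsilon}$, and choose $\eta$ small compared with $\kappa$. Work on the event of Lemma 3.3, and suppose that $h(0)\ge\varepsilon^{-\kappa/2}D$.

The first passage is regular, and it is followed by an excursion ending at a time $t_1\lesssim\log\frac1\varepsilon$. By (3.4),
$$h(t_1)=h(0)+O_\prec(D)\ge\delta.$$
The next passage is therefore regular and contains a zero of $m$. Since $h(0)/\varepsilon$ is exponential with mean one, we conclude that
$$\mathbb Q(\tau_1>\ell)\le\varepsilon^{-\kappa}D/\varepsilon,\qquad\ell=C\log\tfrac1\varepsilon. \tag{3.11}$$

Now return to the stationary law. If $\tau<T$, then $m$ has a last zero in $[0,T]$. Either this zero lies in $[T-\ell,T]$, or it is followed by an interval of length $\ell$ without zeros. By (2.3),
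$$\mathbb P(\tau<T)\le\nu\ell+\nu T\,\mathbb Q(\tau_1>\ell).$$
This proves (1.5). For $\gamma=0$, apply (1.5) with $\kappa/2$ in place of $\kappa$ and with $T=K\varepsilon^{-1/2+\kappa}/\nu$. By (2.2), the right-hand side tends to zero for every fixed $K$. ∎

## 4. Kramers turnover

In this section, we prove Theorem 1.2. Put $\alpha=\gamma/\varepsilon$ and $d=4\alpha/3$. Proposition 3.2 will reduce the successive passages to a random walk, as in the heuristic derivation of [17]. We first compute the relevant statistic of this walk. We then show that, once energy has been dissipated, the other modes do not send $m$ back over the barrier.

Let $S_0$ be exponential with mean one. Let $S_j-S_{j-1}$, $j\ge1$, be independent Gaussians of mean $-d$ and variance $2d$, independent of $S_0$. Put $\mathcal N=\#\{j\ge1:S_j>0\}$.

**Lemma 4.1.** $\mathbb E(-1)^{\mathcal N}=\Upsilon(\alpha)$.

*Proof.* The walk is reversible with respect to $e^{-x}dx$. Consider the associated shift-invariant, $\sigma$-finite measure on two-sided sequences $(S_j)_{j\in\mathbb Z}$. Its restriction to $\{S_0>0\}$ is a probability measure that extends the law above. Almost every sequence has distinct values and tends to $-\infty$ in both directions.

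Let $\mathcal R=\#\{j\in\mathbb Z:S_j>S_0\}$. A shift orbit with more than $k$ positive terms meets each of the sets
$$\{S_0>0,\ \mathcal N=k\},\qquad\{S_0>0,\ \mathcal R=k\}$$
exactly once. Any other orbit meets neither. By shift invariance, $\mathcal N$ and $\mathcal R$ have the same law.

Now $\mathcal R$ is the sum of two independent copies of $\mathcal R_+=\#\{j\ge1:S_j>S_0\}$. Sparre Andersen's theorem [9, Chapter XII] gives
$$\mathbb Ez^{\mathcal R_+}=\exp\Big(-\sum_{j\ge1}\frac{1-z^j}j\,\mathbb P(S_j>S_0)\Big),\qquad|z|\le1.$$
Take $z=-1$, square, and use $\mathbb P(S_j>S_0)=\frac12\operatorname{erfc}\sqrt{j\alpha/3}$. ∎

The next lemma uses the forward–backward martingale decomposition of Lyons and Zheng [16]. It is valid on all time scales.

**Lemma 4.2.** *For $\gamma>0$ and every $j\ge1$,*
$$\mathbb E_{\mathbb Q}\exp\Big(\frac\gamma{4\varepsilon}\Theta(\tau_j)-\frac\gamma2\tau_j\Big)\le1.$$

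*Proof.* The force $f=m-m^3-\zeta$ depends only on $u$, not on its velocity. Define the path functionals
$$X^\pm=\pm\Big(\tfrac12p(\tau_j)^2-\tfrac12p(0)^2-\int_0^{\tau_j}pf\,dt\Big)+\gamma\int_0^{\tau_j}(p^2-\varepsilon)\,dt,$$
$$Y^\pm=\exp\Big(\frac{X^\pm}{2\varepsilon}-\frac\gamma{4\varepsilon}\Theta(\tau_j)\Big).$$
By Itô's formula, $X^+=\sqrt{2\gamma\varepsilon}\,M(\tau_j)$. Hence $Y^+$ is a stopped exponential martingale, and $\mathbb E_{\mathbb Q}Y^+\le1$.

Moving the origin to $\tau_j$ and reversing time exchanges $Y^+$ and $Y^-$. Both functionals are even in $u$, so $\mathbb E_{\mathbb Q}Y^-\le1$ as well. The random variable in the statement equals $(Y^+Y^-)^{1/2}$, and the Cauchy–Schwarz inequality concludes the proof. ∎

*Proof of Theorem 1.2.* Fix $\eta\le1/30$ sufficiently small and put $\theta=\eta/10$. Then $\varepsilon^\theta\le\alpha\le\varepsilon^{-\theta}$.

*Step 1: reduction to the walk.* By the Dambis–Dubins–Schwarz theorem, $M(t)=W(\Theta(t))$ for a Brownian motion $W$ independent of the initial data. The sequence
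$$S_j=h(0)/\varepsilon-dj+\sqrt{2\alpha}\,W(4j/3)$$
has the law in Lemma 4.1. Let $J=\lceil\varepsilon^{-\eta/4}\rceil$. We restrict to the event of Lemma 3.3 and impose three more conditions:

- $|W(a)-W(a')|\le\varepsilon^{-\eta}(|a-a'|+\varepsilon)^{1/2}$ for all $a,a'\in[0,7T_0]$;
- $|S_j|\ge\varepsilon^{1/5}$ for all $0\le j\le5T_0$;
- $S_j<0$ for all $j\ge J$.

The first condition is overwhelming. The second fails with probability $O(T_0\varepsilon^{1/5})=O(\varepsilon^{1/6})$, because each $S_j$ has density at most one. The third is overwhelming, because $\mathbb Q(S_j\ge0)\le\mathbb Ee^{S_j/2}=2e^{-dj/4}$ and $dJ\ge\varepsilon^{-\eta/10}$.

Let $t_j$ be the end of the $j$th excursion, with $t_0=0$. We show by induction that, as long as $t_j\le T_0$, the passage beginning at $t_j$ is regular and $h(t_j)$ has the sign of $S_j$.

The claim holds for $j=0$, since $\delta/\varepsilon\prec\varepsilon^{1/4}$. Suppose that it holds for all earlier indices. Each excursion adds at least one to $\Theta$, and $\Theta\le4T_0$, so $j\le4T_0$. Summing Lemma 3.3 gives $\Theta(t_j)=4j/3+O_\prec(\varepsilon^{1/2})$. By (3.4) and the first condition,
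$$h(t_j)/\varepsilon=S_j+O_\prec(\varepsilon^{1/4}).$$
The second condition now closes the induction.

By Lemma 3.3, $m$ has exactly $\mathcal N\le J$ zeros in $(0,T_0]$. All of them occur before time $CJ\log\frac1\varepsilon\le\varepsilon^{-\eta/3}$. Moreover,
$$\Theta(T_0)\ge cT_0\big/\log\tfrac1\varepsilon. \tag{4.1}$$

*Step 2: no return.* Put $T_1=\varepsilon^{-1-\eta/2}$. If $m$ has a zero in $(T_0,T_1]$, then for some $j\le J+1$ we have $\tau_j\le T_1$ and $\Theta(\tau_j)\ge\Theta(T_0)$. By (4.1) and Lemma 4.2, the probability of this is at most
$$(J+1)\exp\Big(-\frac{c\,\alpha\,\varepsilon^{-\eta}}{4\log(1/\varepsilon)}+\frac\alpha2\varepsilon^{-\eta/2}\Big),$$
which is $O(\varepsilon^A)$ for every $A$.

Outside an event of probability $O(\varepsilon^{1/6})$, the sign of $m$ therefore equals $(-1)^{\mathcal N}$ throughout $[\varepsilon^{-\eta/3},T_1]$. By Lemma 4.1,
$$\mathbb E_{\mathbb Q}\operatorname{sgn}m(t)=\Upsilon(\alpha)+O(\varepsilon^{1/6}),\qquad\varepsilon^{-\eta/3}\le t\le T_1. \tag{4.2}$$

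*Step 3: the reactive flux.* Since the zeros of $m$ are simple, almost surely
$$\mathbf 1_{m(0)m(t)<0}=\sum_{t'\in(0,t):\,m(t')=0}\operatorname{sgn}p(t')\operatorname{sgn}m(t).$$
Each summand is even in $u$, so (2.3) gives
$$\mathbb P\big(m(0)m(t)<0\big)=\nu\int_0^t\mathbb E_{\mathbb Q}\operatorname{sgn}m(t')\,dt'.$$
For $t\ge\varepsilon^{-1/2}$, the interval $[0,\varepsilon^{-\eta/3}]$ contributes $O(\varepsilon^{1/6}\nu t)$. Together with (4.2) and $T_1\ge\varepsilon^{-1-2\theta}$, this proves (1.6).

Finally, the left-hand side of (1.6) is subadditive in $t$ by stationarity. Dividing $[0,t]$ into intervals with lengths in $[\varepsilon^{-1/2},2\varepsilon^{-1/2}]$ gives the upper bound for all $t\ge\varepsilon^{-1/2}$. ∎

## References

[1] J.-M. Azaïs, M. Wschebor, *Level sets and extrema of random processes and fields*, Wiley, 2009.

[2] N. Barashkov, P. Laarne, *Eyring–Kramers law for the hyperbolic $\phi^4$ model*, arXiv:2410.03495.

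[3] N. Berglund, G. Di Gesù, H. Weber, *An Eyring–Kramers law for the stochastic Allen–Cahn equation in dimension two*, Electron. J. Probab. 22 (2017).

[4] N. Berglund, B. Gentz, *Sharp estimates for metastable lifetimes in parabolic SPDEs: Kramers' law and beyond*, Electron. J. Probab. 18 (2013).

[5] J. Bourgain, *Invariant measures for the 2D-defocusing nonlinear Schrödinger equation*, Comm. Math. Phys. 176 (1996).

[6] D. Chandler, *Statistical mechanics of isomerization dynamics in liquids and the transition state approximation*, J. Chem. Phys. 68 (1978).

[7] D. Daley, D. Vere-Jones, *An introduction to the theory of point processes*, Vol. II, Springer, 2008.

[8] G. Da Prato, A. Debussche, *Strong solutions to the stochastic quantization equations*, Ann. Probab. 31 (2003).

[9] W. Feller, *An introduction to probability theory and its applications*, Vol. II, 2nd ed., Wiley, 1971.

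[10] P. Greene, L. Kofman, A. Linde, A. Starobinsky, *Structure of resonance in preheating after inflation*, Phys. Rev. D 56 (1997).

[11] M. Gubinelli, H. Koch, T. Oh, *Renormalization of the two-dimensional stochastic nonlinear wave equations*, Trans. Amer. Math. Soc. 370 (2018).

[12] M. Gubinelli, H. Koch, T. Oh, L. Tolomeo, *Global dynamics for the two-dimensional stochastic nonlinear wave equations*, Int. Math. Res. Not. (2022).

[13] H. A. Kramers, *Brownian motion in a field of force and the diffusion model of chemical reactions*, Physica 7 (1940).

[14] S. Lee, M. Ramil, I. Seo, *Eyring–Kramers law for the underdamped Langevin process*, arXiv:2503.12610.

[15] H. R. Lewis, *Classical and quantum systems with time-dependent harmonic-oscillator-type Hamiltonians*, Phys. Rev. Lett. 18 (1967).

[16] T. Lyons, W. Zheng, *A crossing estimate for the canonical process on a Dirichlet space and a tightness result*, Astérisque 157–158 (1988).

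[17] V. I. Mel'nikov, S. V. Meshkov, *Theory of activated rate processes: exact solution of the Kramers problem*, J. Chem. Phys. 85 (1986).

[18] K. Newhall, E. Vanden-Eijnden, *Metastability of the nonlinear wave equation: insights from transition state theory*, J. Nonlinear Sci. 27 (2017).

[19] T. Oh, L. Thomann, *Invariant Gibbs measures for the 2-d defocusing nonlinear wave equations*, Ann. Fac. Sci. Toulouse Math. 29 (2020).

[20] T. Oh, N. Tzvetkov, *Quasi-invariant Gaussian measures for the two-dimensional defocusing cubic nonlinear wave equation*, J. Eur. Math. Soc. 22 (2020).

[21] D. Pîrvu, A. Shkerin, S. Sibiryakov, *Thermal false vacuum decay is not what it seems*, preprint, 2024.

[22] B. Simon, *The $P(\phi)_2$ Euclidean (quantum) field theory*, Princeton University Press, 1974.

[23] L. Tolomeo, *Ergodicity for the hyperbolic $P(\Phi)_2$-model*, arXiv:2310.02190.

[24] P. Tsatsoulis, H. Weber, *Exponential loss of memory for the 2-dimensional Allen–Cahn equation with small noise*, Probab. Theory Related Fields 177 (2020).
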